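# Sharp anisotropic phase space localization and uniform bounds for matrix bilinear Hilbert transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fraccaroli, Saari and Thiele constructed frequency localized conditional expectations with estimates uniform in a scalar dilation parameter. We prove stronger estimates that are uniform over all contracting matrices, and we determine the exact range of weights and Carleson exponents in which they hold. As an application we prove uniform bounds for matrix bilinear Hilbert transforms in every dimension, in the range $1<p_1,p_2<\infty$, $p>2/3$. No quasiconformality is assumed, and partially degenerate limits are included.

## 1. Results

### 1.1. Notation

Let $\mathcal D_i$ be the set of dyadic cubes $I\subset\mathbb R^d$ of side $\ell(I)=2^i$. We write $|x|$ for the Euclidean norm, $\|A\|$ for the associated operator norm, and $\operatorname{dist}$ for the $\ell^\infty$ distance. Put $e(t)=\exp(2\pi\sqrt{-1}\,t)$ and
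$$\rho_I(x)=1+\operatorname{dist}(x,I)/\ell(I).$$

A *tree* with top $U$ is a finite nonempty family $T$ of dyadic subcubes of a dyadic cube $U$ such that $I\in T$ and $I\subset J\subset U$ imply $J\in T$. These are the families $M_U$ of [1]. Let $E_j$ be the union of the cubes in $T\cap\mathcal D_j$. The distance from a cube $I$ to the tree is measured by
$$D_I=1+\min_{Q\in T}\frac{\ell(Q)+\operatorname{dist}(I,Q)}{\ell(I)} .$$
Thus $D_I\le2$ for $I\in T$.

Fix $\beta>d$ and $0<\kappa<1$. Let $\Phi$ be the class of continuous $\phi$ with $|\phi(x)|\le(1+|x|)^{-\beta}$ and $\hat\phi(\xi)=0$ for $|\xi|\ge1$. Let $\Psi$ consist of the $\psi\in\Phi$ with $\hat\psi(\xi)=0$ for $|\xi|\le\kappa$. Given an invertible matrix $A$ and $I\in\mathcal D_i$, put
$$\phi_i(x)=|\det(2^iA)|^{-1}\phi(2^{-i}A^{-1}x),\qquad [f]^a_{I,p}=\sup_{\phi\in\Phi}|I|^{-1/p}\|\rho_I^{-a}\,\phi_i*f\|_p .$$
Define $\{f\}^a_{I,p}$ in the same way, with $\Psi$ in place of $\Phi$. We always assume $\int|f|(1+|x|)^{-\beta}<\infty$.

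### 1.2. Phase space localization

Phase plane projections were introduced by Muscalu, Tao and Thiele [3] for $d=1$. One-dimensional variants without a degeneration parameter appear in [5, 6]. The strongest uniform result I know is the main theorem of Fraccaroli, Saari and Thiele [1], which reads as follows.

Take $A=2^{-m}\mathrm{Id}$, $\alpha>d$, $\beta=4\alpha$ and $\kappa=1/4$. Let $S'$ be $\max_{I\in T}[f]^\alpha_{I,p}$, computed with $A/4$ in place of $A$. There is a linear map $f\mapsto g$, with $g$ supported in $5U$, such that uniformly in $m$,
$$\|g\|_p\lesssim S'|U|^{1/p},\qquad \sum_{I\in T,\,I\subset J}|I|\,[f-g]^{3\alpha}_{I,p}\lesssim S'|J|,$$
$$\sum_i\sup_{I\in\mathcal D_i,\,I\subset J}\{g\}^{3\alpha}_{I,p}\lesssim S'\sup_U\rho_J^{-\alpha}.$$
The last estimate assumes that $\ell(J)\le\ell(U)$ and that $3J$ contains no cube of $T$ of side at most $\ell(J)$.

**Theorem 1.** *Let $1\le p\le\infty$, $0<r<\infty$, $\alpha\ge0$, and*
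$$\gamma>\max(\alpha,\ d/p,\ d/r),\qquad \beta>\gamma+d .$$
*For every invertible $A$ with $\|A\|\le1$ and every tree $T$ with top $U$, there is a linear map $f\mapsto g\in C_c^\infty(3U)$ with the following properties. With $S=\max_{I\in T}[f]^\alpha_{I,p}$:*

*(a) $\|\rho_I^{-\gamma}g\|_p\le CS\,D_I^{d/p}|I|^{1/p}$ for every dyadic $I$. In particular $\|g\|_p\le CS|U|^{1/p}$.*

*(b) $\displaystyle\sum_{I\in T,\,I\subset J}|I|\big([f-g]^\gamma_{I,p}\big)^r\le CS^r|J|$ for every dyadic $J$.*

*(c) $\{g\}^\gamma_{I,p}\le CS\,D_I^{-(\gamma-d/p)}$ for every dyadic $I$ with $\ell(I)\le\ell(U)$.*

*The constant $C$ depends only on $d,p,r,\alpha,\beta,\gamma,\kappa$.*

This contains the theorem of [1]. Indeed, take $\gamma=3\alpha$ and $r=1$, and note that $S\lesssim S'$. Under the separation hypothesis on $J$, every $I\subset J$ satisfies $D_I\gtrsim(\ell(J)/\ell(I))\inf_U\rho_J$. Summing (c) over scales gives the last estimate of [1], with $\rho_J^{-2\alpha}$ in place of $\rho_J^{-\alpha}$.

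The following features are new.

- The frequency regions may be ellipsoids of arbitrary eccentricity and orientation.
- The loss from $\alpha$ to $3\alpha$ in the weight becomes arbitrarily small, and the size needs no enlarged frequency support.
- The Carleson estimate holds with exponents $r<1$, where it is stronger.
- The bounds on $g$ hold cube by cube, with no separation hypothesis.

The range of $\gamma$ and $r$ is optimal whenever $\alpha>d/p$. This covers all cases considered in [1].

**Theorem 2.** *Let $A=\mathrm{Id}$, $\alpha>d/p$, $0<\gamma\le\max(\alpha,d/r)$ and $\beta>\max(\alpha,\gamma)+d$. There is no constant $C$ such that, for every tree and every bounded $f$, some $g$ satisfies $\|g\|_p\le CS|U|^{1/p}$, (b) and (c). This holds even if $g$ may depend nonlinearly on $f$.*

### 1.3. Uniform bounds

Let $\Gamma=\{(\xi,\xi,\xi):\xi\in\mathbb R^d\}$.

**Theorem 3.** *Let $1<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2<3/2$. There is $n_0=n_0(d,p_1,p_2)$ such that the following holds for all $K\ge1$. Let $L_1,L_2,L_3$ be invertible real $d\times d$ matrices with*
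$$L_1+L_2+L_3=0,\qquad \|L_2^{-1}L_1\|\le K,\qquad\|L_3^{-1}L_1\|\le K .$$
*Let $\mathfrak m\in C^{n_0}(\mathbb R^{3d}\setminus\Gamma)$ satisfy $|\partial^\nu\mathfrak m|\le\operatorname{dist}(\cdot,\Gamma)^{-|\nu|}$ for $|\nu|\le n_0$. For Schwartz functions put*
$$B(f_1,f_2)(x)=\iint \mathfrak m\big(L_1^{-1}\eta_1,L_2^{-1}\eta_2,-L_3^{-1}(\eta_1+\eta_2)\big)\hat f_1(\eta_1)\hat f_2(\eta_2)\,e(x\cdot(\eta_1+\eta_2))\,d\eta_1d\eta_2 .$$
*Then $\|B(f_1,f_2)\|_p\le C(d,p_1,p_2,K)\|f_1\|_{p_1}\|f_2\|_{p_2}$. If $p_2>2$ and $p<2$, one may take $n_0=31d$.*

**Corollary 4.** *Let the exponents be as in Theorem 3, and let $|\partial^\nu\widehat{\mathcal K}(\xi)|\le|\xi|^{-|\nu|}$ for $|\nu|\le n_0$. The operators*
$$\int_{\mathbb R^d}f_1(x-t)f_2(x-Xt)\,\mathcal K(t)\,dt$$
*map $L^{p_1}\times L^{p_2}$ to $L^p$, uniformly over all real matrices $X$ with $\|X\|\le K$ and $\|(\mathrm{Id}-X)^{-1}\|\le K$. Singular $X$ are allowed.*

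These statements compare with earlier work as follows.

- For the one-dimensional bilinear Hilbert transform [7], uniform bounds were obtained in [8, 9, 10]. The range above is due to Uraltsev and Warchalski [12], after the Walsh case [11].
- For $d\ge2$, Fraccaroli, Saari and Thiele [2] proved Theorem 3 when $2<p_1,p_2,p'<\infty$ and every $L_n$ is $K$-quasiconformal. Their hypothesis gives $\|L_n\|\|L_n^{-1}\|\le K$, so it implies ours when $L_1$ is the matrix of least norm.
- Demeter and Thiele [13] treated individual partially degenerate matrices for $d=2$, without uniformity.
- Corollary 4 proves Conjecture 1 of Becker, Durcik and Lin [14] for direct sums of their modules $\mathbf N_n$ and $\mathbf J^{(i)}_n$ with one fixed $i$. Their list of known cases contains no bound for a nilpotent Jordan block of size at least three.
- The recent $L^3\times L^3$ bound for the triangular Hilbert transform [15] gives, by the method of rotations, bounds uniform in all matrices at that exponent for odd homogeneous kernels. Corollary 4 allows general kernels and the whole range above. It does not cover matrices having both $0$ and $1$ as eigenvalues.

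**Sources of the methods.** Cutting off a primitive of a Littlewood–Paley piece and then differentiating is the idea of [1]. The proof of Theorem 3 uses the telescoping argument of [4, 2], tents as in [16], orthogonality as in [7], and localization as in [17, 18]. It uses only sizes of single tiles, as Di Plinio [6] does for the Carleson operator. A joint treatment of the second and third functions also occurs in [11, 12].

## 2. Proof of Theorem 1

Let $I\in\mathcal D_i$. Since $\|A\|\le1$, the ratio $\rho_I(x)/\rho_I(x-y)$ and its reciprocal are at most $1+|2^{-i}A^{-1}y|$. Minkowski's inequality gives
$$\|\rho_I^{a}\,\phi_i*u\|_p\lesssim\|\rho_I^{a}u\|_p\qquad(\phi\in\Phi,\ |a|<\beta-d).\tag{1}$$
Convolution with a fixed Schwartz function maps $\Phi$ into $C\Phi$. Hence $\partial^\nu\Phi\subset C\Phi$ and $\Delta^{-N}\Psi\subset C\Phi$.

### 2.1. Construction

By scaling, assume $\ell(U)=1$. For $j\le0$ put $t_j(x)=2^{-j}\operatorname{dist}(x,E_j)$, which is infinite if $E_j$ is empty. Since $E_{j-1}\subset E_j$,
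$$t_{j-1}\ge2t_j.\tag{2}$$
By mollification, choose smooth $\chi_j$ that equals $1$ near $\{t_j\le1/2\}$, has compact support in $\{t_j<1\}$, and satisfies $|\partial^\nu\chi_j|\lesssim2^{-j|\nu|}$.

Fix an integer $N>\gamma/2$. Let $\hat\tau$ be smooth, supported in the open unit ball, and equal to $1$ for $|\xi|\le1/2$. Define a Schwartz function $\theta$ by $\Delta^N\theta=\tau-2^{-d}\tau(\cdot/2)$. With $e_1,\dots,e_d$ the standard basis, put
$$\mathcal L_j=\Big(\sum_{k=1}^d(2^jAe_k\cdot\nabla)^2\Big)^N .$$
Then $\mathcal L_j\phi_i=4^{N(j-i)}(\Delta^N\phi)_i$ and $\mathcal L_j\theta_j=\tau_j-\tau_{j+1}$. Define
$$g_0=\chi_0\,(\tau_0*f),\qquad g_j=\mathcal L_j\big(\chi_j\,(\theta_j*f)\big)\quad(j<0),\qquad g=\sum_{j\le0}g_j .$$
The sum is finite and $g\in C_c^\infty(3U)$. Define $u_j$ like $g_j$, with $1-\chi_j$ in place of $\chi_j$. Then
$$\sum_{j=k}^0(g_j+u_j)=\tau_k*f.\tag{3}$$

Put
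$$F_j=\sum_{|\nu|\le4N}\big(|(\partial^\nu\tau)_j*f|+|(\partial^\nu\theta)_j*f|\big),\qquad w_j=1_{\{t_j<1\}}F_j,\qquad v_j=1_{\{t_j\ge1/2\}}F_j.$$
Since $\|A\|\le1$, iterated derivatives of $\chi_j$ along the vectors $2^jAe_k$ are uniformly bounded. By the Leibniz rule,
$$|\chi_j(\theta_j*f)|+|\mathcal L_jg_j|\lesssim w_j,\qquad |(1-\chi_j)(\theta_j*f)|+|u_j|\lesssim v_j.\tag{4}$$

Suppose that a cube $W$ of side $2^{j+h}$, $h\ge0$, contains a point with $t_j\le2^{h+1}$. Then $\rho_Q\lesssim2^h$ on $W$ for some $Q\in T\cap\mathcal D_j$. Therefore
$$\|1_WF_j\|_p\lesssim S\,2^{h\alpha}2^{jd/p}.\tag{5}$$

### 2.2. A packing estimate

For integers $j\le0\le h$, let
$$Z_{j,h}=\{t_{j-1}\ge1,\ \ 2^h\le1+t_j<2^{h+1}\}.$$
Let $\mathcal W_{j,h}$ be the set of cubes in $\mathcal D_{j+h}$ that meet $Z_{j,h}$, and let $\mathcal W_h=\bigcup_j\mathcal W_{j,h}$. We claim that, for every cube $Q$ and every $h$,
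$$\sum_{W\in\mathcal W_h,\ W\subset Q}|W|\le4^{d+1}|Q|.\tag{6}$$

By (2), $t_{j-1}\ge2^h$ on $Z_{j,h}$. In each $W\in\mathcal W_{j,h}$ choose a dyadic subcube $W'$ of side $\ell(W)/4$ that meets $Z_{j,h}$. On $W'$ we have $t_j<2^{h+2}$ and $t_{j-1}\ge2^{h-1}$, hence $t_{j-4}\ge2^{h+2}$. So, for fixed $h$, no point lies in more than four cubes $W'$. This proves (6).

### 2.3. Proof of (a)

The sets $Z_{k,0}=\{t_k<1\le t_{k-1}\}$ partition $\{t_0<1\}$. Near a point of $Z_{k,0}$ we have $\chi_j=1$ for $j>k$ and $\chi_j=0$ for $j<k$. By (3) and (4),
$$|g|=|\tau_k*f-u_k|\lesssim F_k\quad\text{on }Z_{k,0}.$$

If $y\in Z_{k,0}$, every $Q\in T$ satisfies $\ell(Q)+\operatorname{dist}(y,Q)\ge2^{k-1}$. Hence $2^{k-1}\le\ell(I)(D_I+\rho_I(y))$. For $R\ge D_I$, the cubes of $\mathcal W_{k,0}$ that meet $Z_{k,0}\cap\{\rho_I\le R\}$ therefore lie in the dilate $CR\,I$. By (5) and (6) with $h=0$,
$$\|1_{\{\rho_I\le R\}}\,g\|_p\lesssim S(R^d|I|)^{1/p}.$$
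Summing over $R=2^lD_I$, $l\ge0$, and using $\gamma>d/p$ proves (a).

### 2.4. Proof of (c)

For $I\in\mathcal D_i$ and $i,j\le0$ we claim that
$$|I|^{-1/p}\|\rho_I^{-\gamma}w_j\|_p\lesssim S\,2^{\gamma(j-i)_+}D_I^{-(\gamma-d/p)}.\tag{7}$$

First let $j\le i$. On each $Q\in\mathcal D_j$ that meets $\{t_j<1\}$, the weight $\rho_I$ is comparable to a constant and $\rho_I\gtrsim D_I$. By (5), $\|1_Qw_j\|_p\lesssim S|Q|^{1/p}$. Thus
$$\|\rho_I^{-\gamma}w_j\|_p\lesssim S\|\rho_I^{-\gamma}1_{\{\rho_I\ge cD_I\}}\|_p,$$
which gives (7).

If $j>i$, apply the case just proved to the ancestor $\hat I\in\mathcal D_j$ of $I$. Then use $\rho_I\ge\rho_{\hat I}$ and $D_{\hat I}\ge2^{i-j-1}D_I$.

For $\phi\in\Phi$ and $\psi\in\Psi$ we have
$$\phi_i*g_j=4^{N(j-i)}(\Delta^N\phi)_i*\big(\chi_j(\theta_j*f)\big)\qquad(j<i),\tag{8}$$
$$\psi_i*g_j=4^{N(i-j)}(\Delta^{-N}\psi)_i*\mathcal L_jg_j\qquad(j\ge i).$$
Apply (1), (4) and (7), and sum over $j$. Since $2N>\gamma$, this proves (c).

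### 2.5. Proof of (b)

We may assume $r\le p$. Indeed, (b) with $J=I$ gives $[f-g]^\gamma_{I,p}\lesssim S$, so (b) for one exponent implies (b) for all larger exponents.

For $I\in T\cap\mathcal D_i$, let $k=k(I)\le i$ be the least index with $I\cap E_k\neq\emptyset$. By (3),
$$f-g=(f-\tau_k*f)-\sum_{j<k}g_j+\sum_{j=k}^0u_j .$$

The first term has seminorm $[\cdot]^\gamma_{I,p}$ equal to zero if $k<i$. If $k=i$, its seminorm is $O(S)$, because $\phi-\phi*\tau\in C\Phi$. By (7) and (8), the second term has seminorm $O(4^{-N(i-k)}S)$.

The height $i-k(I)$ strictly increases under strict inclusion of cubes. Cubes of equal height are therefore disjoint, and the first two terms satisfy (b).

For the third term, put $n=j-i$ and
$$b_{I,n}=|I|^{-1/p}\|\rho_I^{-\gamma}v_{i+n}\|_p\quad\text{if }k(I)\le i+n\le0,$$
and put $b_{I,n}=0$ otherwise. By (1), (4) and the analogue of (8) for $u_j$,
$$[u_j]^\gamma_{I,p}\lesssim\min(1,4^{Nn})\,b_{I,n}.\tag{9}$$

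By (2), the sets $Z_{j,h}$, $h\ge0$, cover $\{t_j\ge1/2\}$. Let $W\in\mathcal W_{j,h}$, and let $y\in W\cap Z_{j,h}$ satisfy $t_j(y)\ge1/2$. Then $t_j(y)\ge2^{h-1}$. Since $I$ meets $E_j$,
$$\ell(I)\rho_I(y)\ge\operatorname{dist}(y,E_j)\ge\ell(W)/2.$$
Also $\ell(I)\rho_I(y)\ge\operatorname{dist}(x,W)$ for every $x\in I$. Hence $\rho_I(y)\gtrsim2^{n+h}\rho_W(x)$. Using (5) and $r\le p$, we obtain, for every $x\in I$,
$$b_{I,n}^r\lesssim S^r2^{-nr(\gamma-d/p)}\sum_{h\ge0}2^{-hr(\gamma-\alpha)}\sum_{W\in\mathcal W_{i+n,h}}\rho_W(x)^{-\gamma r}.\tag{10}$$

Since $\gamma r>d$, we have
$$\int_J\ \sum_{W\in\mathcal W_h,\ \ell(W)\le2^{n+h}\ell(J)}\rho_W^{-\gamma r}\lesssim(1+|n|+h)|J|.\tag{11}$$
To see this, split the cubes $W$ into three groups.

- Each scale larger than $\ell(J)$ contributes $O(|J|)$.
- The cubes of side at most $\ell(J)$ inside $3J$ contribute $O(|J|)$ in total, by (6).
- The cubes of side $2^{-l}\ell(J)$, $l\ge0$, outside $3J$ contribute $O(2^{-l(\gamma r-d)}|J|)$.

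Integrate (10) over $I$, sum over $I\subset J$, and use (11) and $\gamma>\alpha$. This gives
$$\sum_{I\in T,\,I\subset J}|I|\,b_{I,n}^r\lesssim S^r(1+|n|)2^{-nr(\gamma-d/p)}|J| .$$
Since $0<\gamma-d/p<2N$, the factor in (9) makes this bound decay exponentially in $|n|$. The triangle inequality, or the $r$-triangle inequality if $r<1$, completes the proof. ∎

## 3. Proof of Theorem 2

Suppose that such a constant exists, and let $U=[0,1)^d$.

**The case $\gamma\le\alpha$.** Let $T$ consist of all dyadic subcubes of $U$ of side at least $2^{-n}$. Let $\omega\ne0$ be a Schwartz function with $\hat\omega$ compactly supported in $\{1/2<|\xi|<1\}$. Put
$$f=\sum_{l=-n}^0f^l,\qquad f^l(x)=(2^{-l}R)^\alpha\,\omega(2^{-l}(x-Re_1)).$$

For $I\in T\cap\mathcal D_i$, only the terms with $l\ge i$ contribute to $[f]^\alpha_{I,p}$. As $R\to\infty$,
$$|I|^{-1/p}\|\rho_I^{-\alpha}f^l\|_p\to2^{(i-l)(\alpha-d/p)}\|\omega\|_p.$$
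By (1), $S\lesssim1$ once $R$ is large in terms of $n$. Hence $\|g\|_p\lesssim1$.

There is a fixed $\phi\in C\Phi$ with $\phi_i*f=f^i$. On the ball of radius $2^i$ about $Re_1$, the $L^p$ average of $f^i$ is a positive constant times $(2^{-i}R)^\alpha$. On the same ball, $\rho_I^{-\gamma}\gtrsim(2^{-i}R)^{-\alpha}$. Since $\|\phi_i*g\|_p\lesssim1$, for large $R$ we get $[f-g]^\gamma_{I,p}\gtrsim1$ for all $I\in T$. The left side of (b) with $J=U$ is then $\gtrsim n$, a contradiction.

**The case $\alpha<\gamma\le d/r$.** Take integers $a>h\ge2$. Call $U$ the cube of generation $0$. Split each cube $Q$ of generation $k<2^{ad}$ into $2^{ad}$ equal cubes. Delete one of them, $W_Q$, and assign the others to generation $k+1$. The deleted cubes are disjoint, and
$$\sum_Q|W_Q|=1-(1-2^{-ad})^{2^{ad}}\ge1/2 .$$

Let $I_Q$ be the dyadic cube of side $2^{-h}\ell(W_Q)$ containing the centre of $W_Q$. Let $T$ consist of the dyadic subcubes of $U$ that have side at least $\min_Q\ell(I_Q)$ and lie in no deleted cube. Put $f=\sum_Q1_{I_Q}$. Then $S\lesssim1$, because $|f|\le1$ and $\alpha>d/p$.

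Fix a nonzero $\psi\in\Psi$, and write $\ell(I_Q)=2^i$. Consider $L^p$ averages over $I_Q$.

- The average of $\psi_i*1_{I_Q}$ is a fixed constant, which is positive by analyticity.
- The average of $\psi_i*(f-1_{I_Q})$ is $O(2^{-h(\beta-d)})$, since $f-1_{I_Q}$ vanishes on $W_Q$.
- The average of $\psi_i*g$ is $O(2^{-h(\gamma-d/p)})$ by (c), since $D_{I_Q}\gtrsim2^h$.

Fix $h$ large, independently of $a$, so that the average of $\psi_i*(f-g)$ is $\gtrsim1$. Every $I\in\mathcal D_i$ in $Q\setminus W_Q$ belongs to $T$ and satisfies
$$\big([f-g]^\gamma_{I,p}\big)^r\gtrsim\big(2^{-i}\operatorname{dist}(I,I_Q)\big)^{-d}.$$
These cubes contribute $\gtrsim a|I_Q|=a2^{-hd}|W_Q|$ to (b). Different $Q$ give different cubes $I$. The total is thus $\gtrsim a2^{-hd}$, and letting $a\to\infty$ gives a contradiction. ∎

## 4. A tree estimate

We turn to Theorem 3. After a linear change of variables we may assume $L_1=K\,\mathrm{Id}$. Put $A_n=(L_n^{-1})^{\mathsf T}$, so that $\|A_n\|\le1$. Since $L_1+L_2+L_3=0$,
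$$\|L_2^{-1}L_3\|\le 2K,\qquad\|L_3^{-1}L_2\|\le2K.\tag{12}$$

Dilates and seminorms applied to the $n$-th function always use the matrix $A_n$. Constants may now depend on $K$. We fix
$$\alpha=6d,\qquad\gamma=7d,\qquad\beta\ge9d.$$

In this section $\phi^1,\phi^2,\phi^3\in\Phi$, and at least one of them lies in $\Psi$. The coefficients satisfy $|c_j|\le1$, and only finitely many are nonzero. The exponents satisfy $1<q_n<\infty$ and $\sum_n1/q_n=1$.

**Lemma 5.** $\displaystyle\Big|\sum_jc_j\int\prod_{n=1}^3\phi^n_j*g_n\Big|\lesssim\prod_{n=1}^3\|g_n\|_{q_n}$.

*Proof.* We use three classical $L^q$ estimates: those for $\sup_j|\phi_j*u|$, for $(\sum_j|\phi_j*u|^2)^{1/2}$ when $\int\phi=0$, and for $\sup_k|\sum_{j\ge k}c_j\psi_j*u|$ when $\psi\in\Psi$. By a change of variables, their constants do not depend on the matrix.

Call a sum *good* if two factors are controlled by square functions and the third by one of these maximal functions. Good sums obey the required bound, by the Cauchy–Schwarz and Hölder inequalities.

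Put $\lambda=\kappa/(3K)$. Let $\hat\chi$ be smooth, supported in $\{|\xi|<\lambda\}$, and equal to $1$ for $|\xi|\le\lambda/2$. Write each $\phi^n$ as $\widehat{\phi^n}(0)\chi$ plus a function of mean zero. All resulting sums are good, except the one in which a factor $\phi^n\in\Psi$ is paired with two copies of $\chi$.

If $n=2$ or $n=3$, that sum vanishes. Indeed, the relation $\eta_1+\eta_2+\eta_3=0$ between the frequencies, together with (12), forces $|2^jL_n^{-1}\eta_n|\le3K\lambda=\kappa$.

If $n=1$, put $a_j=\chi_j*g_2$, $b_j=\chi_j*g_3$ and $V_k=\sum_{j\ge k}c_j\phi^1_j*g_1$. Let $j_0$ be the least index with $c_j\ne0$. Summation by parts turns the sum into
$$\int V_{j_0}a_{j_0}b_{j_0}+\sum_{k>j_0}\int V_k\big((a_k-a_{k-1})b_k+a_{k-1}(b_k-b_{k-1})\big).$$
The first term is bounded by Hölder's inequality. Fix $l$ with $3K2^{-l}<\lambda/2$. The Fourier supports give $\int V_{k+l}(a_k-a_{k-1})b_{k+l}=0$. Hence
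$$\int V_k(a_k-a_{k-1})b_k=\int(V_k-V_{k+l})(a_k-a_{k-1})b_{k+l}+\int V_k(a_k-a_{k-1})(b_k-b_{k+l}).$$
Both terms give good sums. The term containing $b_k-b_{k-1}$ is treated in the same way. ∎

For a tree $T$ with top $U$, put
$$\Pi_T(f_1,f_2,f_3)=\sum_jc_j\int_{E_j}\prod_{n=1}^3\phi_j^n*f_n,\qquad S_q(f_n)=\max_{I\in T}[f_n]^\alpha_{I,q}.$$

**Lemma 6.** $\displaystyle|\Pi_T(f_1,f_2,f_3)|\lesssim|U|\prod_{n=1}^3S_{q_n}(f_n)$.

*Proof.* By homogeneity, assume that the three sizes equal $1$. We may also assume $c_j=0$ when $E_j=\emptyset$. Let $g_n$ be given by Theorem 1 for $f_n$, with $A=A_n$, $p=q_n$ and $r=1$. By (a) and (1),
$$[g_n]^\gamma_{I,q_n}\lesssim D_I^{d/q_n}.$$

Replace the $f_n$ by the $g_n$ one at a time. By Hölder's inequality on each $I\in T$ and by (b), this changes $\Pi_T$ by $O(|U|)$.

Next replace each $E_j$ by $\mathbb R^d$. The resulting form is $O(|U|)$ by Lemma 5 and (a). Using (c) for the factor in $\Psi$, the error in this replacement is at most a constant times
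$$\sum_{I\notin T,\ \ell(I)\le\ell(U)}|I|\,D_I^{-6d}.$$

The cubes outside $3U$ contribute $O(|U|)$, because $D_I\ge\operatorname{dist}(I,U)/\ell(I)$. Among the remaining cubes, let $V$ be a maximal one. Every cube of $T$ either contains $V$ or is disjoint from it. Thus $D_I\ge1+\operatorname{dist}(I,V^c)/\ell(I)$ for $I\subset V$, and the subcubes of $V$ of side $2^{-l}\ell(V)$ contribute $O(2^{-l}|V|)$. The cubes $V$ are disjoint and lie in $3U$, so the error is $O(|U|)$. ∎

## 5. Proof of Theorem 3

Fix $0<\varepsilon<1/10$, to be chosen in terms of the exponents. Let $\beta=7d/\varepsilon$ and $n_0>3\beta+3d$. Let $\Phi^\circ$ consist of the $\phi\in\Phi$ with $\hat\phi(\xi)=0$ for $|\xi|\ge1/3$. Write $f_{n,\xi}(x)=e(-x\cdot L_n\xi)f_n(x)$.

### 5.1. The model form

Choose nonnegative $w_0\in C_c^\infty(\mathbb R^d)$ and $w_1\in C_c^\infty(\mathbb R^{2d}\setminus\{0\})$ with $\int w_0=1$ and $\sum_jw_1(2^j\cdot)=1$ away from $0$. Take their supports so close to the origin that
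$$w(z)=w_0(z_1)\,w_1(z_2-z_1,z_3-z_1)$$
is supported where all $|z_n|<1/6$. For $R\in\mathbb N$, the symbols
$$\mathfrak m_R(\zeta)=\mathfrak m(\zeta)\sum_{|j|\le R}\int_{|\xi|\le R}w\big(2^j(\zeta-(\xi,\xi,\xi))\big)\,2^{jd}d\xi$$
converge boundedly to $\mathfrak m$ off $\Gamma$. By dominated convergence and Fatou's lemma, it suffices to bound the corresponding operators $B_R$ uniformly in $R$. Each $B_R$ has an integrable kernel.

Split $w$ into finitely many smooth pieces $w^Q$. Each piece is supported in the middle half of a small cube $Q=Q_1\times Q_2\times Q_3$, which has positive distance from $\Gamma$ and satisfies $Q_n\subset\{|z|<1/3\}$.

Expand $\mathfrak m((\xi,\xi,\xi)+2^{-j}z)\,w^Q(z)$ in a Fourier series on $Q$. Multiply the series by a tensor product cutoff that is supported in $Q$ and equals $1$ on its middle half. The coefficient with index $k\in\mathbb Z^{3d}$ is $O((1+|k|)^{-n_0})$, uniformly in $j$ and $\xi$. Each of the three tensor factors of that term is the Fourier transform of a member of $C(1+|k|)^\beta\Phi^\circ$.

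Since $n_0>3\beta+3d$ and $\sum_nL_n=0$, the form $\int B_R(f_1,f_2)f_3$ is a linear combination, with coefficients bounded in $\ell^1$, of forms
$$\Lambda=\sum_{|j|\le R}\int c(j,\xi)\int_{\mathbb R^d}\prod_{n=1}^3\varphi^n_j*f_{n,\xi}\;dx\;2^{jd}d\xi .\tag{13}$$
Here $|c(j,\xi)|\le1_{\{|\xi|\le R\}}$ and $\varphi^n\in\Phi^\circ$. Since the cubes $Q$ stay away from $\Gamma$, there is $\kappa=\kappa(d)>0$ such that
$$\text{on every closed ball of radius }\kappa,\text{ at least one }\widehat{\varphi^n}\text{ vanishes identically.}\tag{14}$$

### 5.2. A major subset and a stopping time

Let $H_1,H_2,H_3$ be sets of finite positive measure, and put $y_n=|H_n|/|H_3|$ for $n=1,2,3$.

Write $A=A_2$ and $|x|_A=|A^{-1}x|$, so that $|x|_A\ge|x|$. By (12), the corresponding norm for $A_3$ is comparable to $|\cdot|_A$. An *$A$-ball* is a ball for $|\cdot|_A$. Let $M$ be the Hardy–Littlewood maximal operator, and let $M_A$ be the uncentred maximal operator over $A$-balls.

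If $C_0=C_0(d)$ is large, there is a compact set $H\subset H_3$ with $|H|\ge|H_3|/2$ such that

- $M1_{H_n}\le C_0y_n$ on $H$ for $n=1,2$;
- $|H_2\cap O|\le C_0y_2|H_3\cap O|$ for every $A$-ball $O$ centred in $H$.

The first property follows from the maximal theorem. For the second, the Besicovitch covering theorem shows that the points of $H_3$ at which it fails have measure at most $C_d|H_2|/(C_0y_2)=C_d|H_3|/C_0$.

Put $v=\min(1,C_0y_2M_A1_{H_3})$ and
$$h_1=1_{H_1},\qquad h_2=1_{H_2},\qquad h_3=1_H,\qquad h_4=v^2.$$
From now on $|f_n|\le h_n$ for $n=1,2,3$. In particular,
$$\frac1{|O|}\int_O|f_2|\le\inf_Ov\quad\text{for every $A$-ball $O$ centred in }H.\tag{15}$$

Write $\langle h\rangle_I=|I|^{-1}\int h\rho_I^{-5d}$. For $I\subset J$ and $h\ge0$, splitting the integral at $3J$ gives
$$\langle h\rangle_I\lesssim\inf_IM(h1_{3J})+\langle h\rangle_J.$$
So, for large $C_1$, the maximal cubes $I\subset J$ with $\langle h_n\rangle_I>C_1\langle h_n\rangle_J$ for some $n\le4$ cover at most half of $J$.

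Start from the cubes in $\mathcal D_R$ and iterate this stopping rule. This partitions $\bigcup_{|j|\le R}\mathcal D_j$ into trees $\mathcal C_J$ with tops $J\in\mathcal S$. The cubes $J\in\mathcal S$ contain pairwise disjoint subsets of measure at least $|J|/2$.

In the next three subsections we fix $J\in\mathcal S$, and write $\mathcal C=\mathcal C_J$ and $\delta_n=\langle h_n\rangle_J$. Thus $0<\delta_n\lesssim1$, and $\langle h_n\rangle_I\lesssim\delta_n$ for $I\in\mathcal C$. For $I\in\mathcal C\cap\mathcal D_i$ and $n\le3$, define
$$s_n(I,\xi)=\sup_{\phi\in\Phi^\circ}|I|^{-1/2}\|\rho_I^{-\alpha}\,\phi_i*f_{n,\xi}\|_2 .$$
By (1), $s_n\lesssim\delta_n^{1/2}$. A smooth partition of unity on the closed unit ball, subordinate to balls of radius $1/3$ centred in it, gives
$$[f_{n,\zeta}]^\alpha_{I,2}\lesssim\sup_{|\xi-\zeta|\le1/\ell(I)}s_n(I,\xi).\tag{16}$$

### 5.3. Covering by tents

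The *tent* with top $(U,\zeta)\in\mathcal C\times\mathbb R^d$ is
$$\Big\{(I,\xi)\in\mathcal C\times\mathbb R^d:\ I\subset U,\ \ |\xi-\zeta|\le\frac{2}{3\ell(I)}\Big\}.$$

**Lemma 7.** *For $\lambda>0$, the set $\{s_n>\lambda\}$ is covered by finitely many tents whose tops satisfy $\sum|U|\lesssim\lambda^{-2}\delta_n|J|$.*

*Proof.* To $P=(I,\xi)$ attach the tile $I\times O_P$, where $O_P$ is the open ball of radius $1/(3\ell(I))$ about $\xi$. Let $\mathcal P\subset\{s_n>\lambda\}$ be finite, with pairwise disjoint tiles. We first show that
$$\sum_{P\in\mathcal P}|I_P|\lesssim\lambda^{-2}\delta_n|J|.\tag{17}$$

By duality and (1), for each $P=(I,\xi)\in\mathcal P$ there is a function $a_P$ with Fourier support in $L_n\overline{O_P}$ such that
$$\int f_n\overline{a_P}\ge\lambda|I|,\qquad\|\rho_I^{6d}a_P\|_2\lesssim|I|^{1/2}.$$
Let $\varpi(x)=(1+|x-x_J|^2/\ell(J)^2)^{2d}$, where $x_J$ is the centre of $J$, and put $b_P=\varpi a_P$. Multiplication by a polynomial does not enlarge the Fourier support. Since $\varpi\approx\rho_J^{4d}\le\rho_I^{4d}$, we have $\|\rho_I^{2d}b_P\|_2\lesssim|I|^{1/2}$. Moreover,
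$$\lambda\sum_P|I_P|\le\|f_n/\varpi\|_2\Big\|\sum_Pb_P\Big\|_2\lesssim(\delta_n|J|)^{1/2}\Big\|\sum_Pb_P\Big\|_2 .$$
So (17) follows once we show $\|\sum_Pb_P\|_2^2\lesssim\sum_P|I_P|$.

Fix $P=(I,\xi)$. Consider the $P'=(I',\xi')\in\mathcal P$ with $\ell(I')\le\ell(I)$ and $\int b_P\overline{b_{P'}}\ne0$. Each $O_{P'}$ meets $O_P$, so it contains a translate of $O_P$ lying in $3O_P$. As the tiles are disjoint, no point lies in $I'$ for more than $3^d$ of these $P'$.

For $x\in I'$ and all $y$ we have $\rho_I(x)\le2\rho_I(y)\rho_{I'}(y)$. With $F=|\rho_I^db_P|^2$, it follows that
$$\Big|\int b_P\overline{b_{P'}}\Big|\lesssim|I'|^{1/2}\|\rho_{I'}^{-2d}b_P\|_2\lesssim|I'|\inf_{I'}\big(\rho_I^{-d}(MF)^{1/2}\big).$$
By the bounded overlap and Kolmogorov's inequality, the sum over $P'$ is at most a constant times
$$\int\rho_I^{-d}(MF)^{1/2}\lesssim\sum_{l\ge0}2^{-ld}|2^lI|^{1/2}\|F\|_1^{1/2}\lesssim|I|.$$
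This proves (17).

Since $\mathcal C$ is finite, (17) bounds the cardinality of $\mathcal P$. Choose $\mathcal P$ greedily, exhausting each scale before passing to smaller cubes. The tile of any $(I,\xi)\in\{s_n>\lambda\}$ then meets the tile of some $(U,\zeta)\in\mathcal P$ with $\ell(U)\ge\ell(I)$. Hence $(I,\xi)$ lies in the tent with top $(U,\zeta)$. ∎

### 5.4. Trees and single tiles

For $k\in\mathbb Z$, put $\sigma_n=2^k\delta_n^{1/2}$ and $\Theta_k=\min(\Theta_k',\Theta_k'')$, where
$$\Theta_k'=\min(\sigma_1,\delta_1)(\sigma_2\sigma_3)^{1-\varepsilon},\qquad\Theta_k''=\sigma_1(\delta_4^{1/2}\sigma_3)^{1-\varepsilon}.$$

**Lemma 8.** *(i) If $T\subset\mathcal C$ is a tree with top $U$ and $S_2(f_n)\lesssim\sigma_n$ for $n=1,2,3$, then $|\Pi_T(f_1,f_2,f_3)|\lesssim\Theta_k|U|$.*

*(ii) If $I\in\mathcal C\cap\mathcal D_i$ and $s_n(I,\xi)\lesssim\sigma_n$ for $n=1,2,3$, then $\int_I\prod_n|\varphi^n_i*f_{n,\xi}|\lesssim\Theta_k|I|$.*

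*Proof.* **The bound by $\Theta'_k$.** Let $q=2/(1-\varepsilon)$. Since $|f_n|\le1$, Hölder's inequality gives $S_q(f_n)\lesssim\sigma_n^{1-\varepsilon}$ for $n=2,3$.

For the first function, $A_1=K^{-1}\mathrm{Id}$. Thus $\phi_i*f_1$ is reproduced by convolution with an isotropic Schwartz kernel at scale $2^i$. By Young's inequality, with the weight moved as in (1), the quantity $|I|^{-1/t}\|\rho_I^{-\alpha}\phi_i*f_1\|_t$ is bounded by a constant times its value at any smaller exponent $t\ge1$. Comparing with $t=2$ and $t=1$ gives
$$S_{1/\varepsilon}(f_1)+S_\infty(f_1)\lesssim\min(\sigma_1,\delta_1).\tag{18}$$
Lemma 6 with exponents $(1/\varepsilon,q,q)$ gives the bound by $\Theta_k'$ in (i). The same estimates for a single kernel, with Hölder's inequality on $I$, give it in (ii).

**The bound by $\Theta_k''$ in (ii).** Let $\varrho(x)=1+2^{-i}\min_{z\in H}|x-z|_A$. For $l\ge0$, the $A$-ball of radius $2^{i+l}$ about $x$ lies in an $A$-ball of radius $2^{i+l}\varrho(x)$ centred in $H$. By (15),
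$$|\varphi^2_i*f_{2,\xi}|\lesssim\varrho^dv.$$
Since $f_3$ is supported in $H$, we also have $|\varphi^3_i*f_{3,\xi}|\lesssim\varrho^{d-\beta}$. As $\varepsilon(\beta-d)\ge d$, the product of these two functions is at most a constant times $v|\varphi^3_i*f_{3,\xi}|^{1-\varepsilon}$. Its average over $I$ is therefore $O(\delta_4^{1/2}\sigma_3^{1-\varepsilon})$. The first factor is $O(\sigma_1)$ on $I$, and $\delta_4\lesssim1$, so the bound follows.

**The bound by $\Theta_k''$ in (i).** Partition $\mathbb R^d\setminus H$ into the images $W$ under $A$ of the Whitney cubes of $\mathbb R^d\setminus A^{-1}H$. Let $r_W$ be the side of $A^{-1}W$. Put
$$b_W=1_W\Big(f_2-\frac1{|W|}\int_Wf_2\Big),\qquad b=\sum_Wb_W.$$
By (15) and Lebesgue differentiation,
$$|f_2-b|\lesssim v\ \text{ a.e.},\qquad\|b_W\|_1\lesssim|W|\inf_Wv.$$
Since $v^q\le v^2$, (1) gives $S_q(f_2-b)\lesssim\delta_4^{1/q}$. Lemma 6 yields $|\Pi_T(f_1,f_2-b,f_3)|\lesssim\Theta_k''|U|$.

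It remains to treat $b$. Put $G_j=1_{E_j}|\phi^3_j*f_3|$ and $G=\sup_jG_j$. Apply Theorem 1 to $f_3$ with $p=r=2$, obtaining $g_3$. Then
$$\|G\|_2^2\lesssim\|M_Ag_3\|_2^2+\sum_{I\in T}|I|\big([f_3-g_3]^\gamma_{I,2}\big)^2\lesssim\sigma_3^2|U|.\tag{19}$$

Let $\omega(x)=(1+|x|)^{-\beta}$, dilated with the matrix $A$. Fix $W$ and $j$ with $2^j\le\ell(U)$, and put $t=r_W/2^j$. Since $b_W$ has mean zero and $|\nabla\phi^2|\lesssim\omega$, we have $|\phi^2_j*b_W|\lesssim\min(1,t)\,\omega_j*|b_W|$. Therefore
$$\int|\phi_j^2*b_W|\,G_j\lesssim\min(1,t)\,\|b_W\|_1\sup_W(\omega_j*G_j).\tag{20}$$

We bound the supremum in two ways. First, for $y,z\in W$ and $x\in U$,
$$(1+2^{-j}|x-y|_A)^{-\beta}\lesssim(1+t)^{5d}(1+2^{-j}|x-z|_A)^{-5d},$$
and $1+2^{-j}|x-z|_A\ge\rho_U(z)$. Hence, for every $z\in W$,
$$\sup_W(\omega_j*G_j)\lesssim(1+t)^{5d}\rho_U(z)^{-3d}M_AG(z).$$
Second, $G_j\lesssim\omega_j*1_H$ and $\omega*\omega\lesssim\omega$. The Whitney property then gives
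$$\sup_W(\omega_j*G_j)\lesssim(1+t)^{d-\beta}.$$
Take the geometric mean of these bounds with weights $1-\varepsilon$ and $\varepsilon$. Since $\varepsilon(\beta-d)\ge6d$,
$$\sup_W(\omega_j*G_j)\lesssim(1+t)^{-1}\inf_W(\rho_U^{-3d}M_AG)^{1-\varepsilon}.$$

Insert this in (20), sum over $j$ and $W$, and use (18). Then apply Hölder's inequality:
$$\begin{aligned}|\Pi_T(f_1,b,f_3)|&\lesssim\sigma_1\int v\,(\rho_U^{-3d}M_AG)^{1-\varepsilon}\\&\le\sigma_1\|\rho_U^{-5d/2}v\|_2\,\|M_AG\|_2^{1-\varepsilon}\,\|\rho_U^{-(1/2-3\varepsilon)d}\|_{2/\varepsilon}.\end{aligned}$$
By (19) and $\varepsilon<1/10$, this is $O(\sigma_1\delta_4^{1/2}\sigma_3^{1-\varepsilon}|U|)$. ∎

### 5.5. The local estimate

Split the $x$-integral at scale $j$ in (13) over the cubes of $\mathcal D_j$. Let $\Lambda_{\mathcal C}$ be the part that comes from cubes in $\mathcal C$.

**Lemma 9.** *With $a=(1-\varepsilon)(1-2\varepsilon)/2$,*
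$$|\Lambda_{\mathcal C}|\lesssim|J|\min\big(\delta_1^2\delta_2\delta_3,\ \delta_1\delta_3\delta_4\big)^a.$$

*Proof.* Give $\mathcal C\times\mathbb R^d$ the measure $\mu$ that equals $|I|^2d\xi$ on $\{I\}\times\mathbb R^d$. Then $\Lambda_{\mathcal C}$ is the $\mu$-integral of
$$c(i,\xi)\,\frac1{|I|}\int_I\prod_n\varphi^n_i*f_{n,\xi},\qquad\text{where }\ell(I)=2^i .$$

For each $k$, apply Lemma 7 with $\lambda=2^k\delta_n^{1/2}$ for $n=1,2,3$. This gives a finite family $\mathcal F_k$ of tents with $\sum|U|\lesssim4^{-k}|J|$. Since $s_n\lesssim\delta_n^{1/2}$, we may take $\mathcal F_k$ empty for $k>C$. List all the tents in order of decreasing $k$. The integrand vanishes outside their union.

Fix a tent in $\mathcal F_k$ with top $(U,\zeta)$, and let $\Omega$ be this tent minus all earlier tents. Outside the earlier tents, $s_n\le2\sigma_n$ for $n=1,2,3$. We claim that the integral over $\Omega$ is $O(\Theta_k|U|)$.

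Let $T$ consist of the $I\in\mathcal C$ with $I\subset U$ for which no earlier top $(U',\zeta')$ satisfies
$$I\subset U'\quad\text{and}\quad|\zeta-\zeta'|\le2/\ell(I).\tag{21}$$
Condition (21) passes to subcubes, so $T$ is either empty or a tree with top $U$.

*Cubes in $T$.* If $I\in T$ and $|\xi-\zeta|\le1/\ell(I)$, then $(I,\xi)$ lies in no earlier tent. By (16), $S_2(f_{n,\zeta})\lesssim\sigma_n$. Also, $\Omega$ contains the whole slice of the tent over each $I\in T$.

Substitute $\xi=\zeta+2^{-j}z$ at scale $j$. Since $\sum_nL_n=0$, the modulations cancel. The part of the integral over cubes in $T$ becomes
$$\int_{|z|\le2/3}\Pi_T(f_{1,\zeta},f_{2,\zeta},f_{3,\zeta})\,dz,$$
where $\Pi_T$ is formed with $c_j=c(j,\zeta+2^{-j}z)$ and $\phi^n(x)=e(z\cdot x)\varphi^n(x)$. These kernels lie in $\Phi$, and by (14) one of them lies in $\Psi$. Lemma 8(i), applied to the functions $f_{n,\zeta}$, bounds this part by $O(\Theta_k|U|)$.

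*Cubes not in $T$.* Let $V\subset U$ be a maximal cube of $\mathcal C\setminus T$ inside $U$. It satisfies (21) for some earlier top $(U',\zeta')$. For $I\subset V$, the slice of $\Omega$ over $I$ lies in the difference of two balls of radius $2/(3\ell(I))$ whose centres are at most $2/\ell(V)$ apart. Its $\mu$-measure is therefore $O(|I|\ell(I)/\ell(V))$.

Summing over $I\subset V$, and then over the disjoint cubes $V$, shows that this part of $\Omega$ has measure $O(|U|)$. Lemma 8(ii) proves the claim.

Put $Y=\min(\delta_1^2\delta_2\delta_3,\delta_1\delta_3\delta_4)^{(1-\varepsilon)/2}$. Since $\delta_n\lesssim1$, the definition of $\Theta_k$ gives
$$\frac{|\Lambda_{\mathcal C}|}{|J|}\lesssim\sum_{k\le C}4^{-k}\Theta_k\lesssim\sum_{k\le C}\min\big(2^{(1-2\varepsilon)k},\,2^{-2\varepsilon k}Y\big)\lesssim Y^{1-2\varepsilon}.\qquad∎$$

### 5.6. Summation and interpolation

Put $y_4=y_2^2$. For $n=1,\dots,4$ we have $\int h_n\lesssim y_n|H_3|$, and $Mh_n\lesssim y_n$ on $H$. Suppose that
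$$a_n\ge0,\qquad s=\sum_{n=1}^4a_n>1,\qquad a_1+a_2+a_4\le4a_3.$$
We claim that
$$\sum_{J\in\mathcal S}|J|\prod_{n=1}^4\big(\langle h_n\rangle_J/y_n\big)^{a_n}\lesssim|H_3|.\tag{22}$$

With $\varrho=\min_H\rho_J$, we have $\langle h_n\rangle_J\lesssim\varrho^dy_n$ and $\langle h_3\rangle_J\lesssim\varrho^{-4d}$. So the product in (22) is $O(1)$. If it exceeds $2^{-ls}$, then $\langle h_n\rangle_J>2^{-l}y_n$ for some $n$. In that case $J$ lies in $\bigcup_n\{Mh_n>c2^{-l}y_n\}$, which has measure $O(2^l|H_3|)$. By the disjoint subsets from Section 5.2, these cubes satisfy $\sum|J|\lesssim2^l|H_3|$. Summing over $l\ge-C$ proves (22).

Consider the following open subsets of $(0,1)^2$:
$$\mathcal R_1=\{x_2<\tfrac12,\ x_1+x_2>\tfrac12\},\qquad\mathcal R_2=\{x_1<\tfrac12,\ 2x_1+x_2>1\}.$$
Let $(x_1,x_2)$ lie in one of them, and take $\varepsilon$ small, so that $a$ is close to $1/2$. Choose
$$(a_1,a_2,a_3,a_4)=\begin{cases}(x_1,x_2,a,0)&\text{on }\mathcal R_1,\\ (x_1,0,a,x_2/2)&\text{on }\mathcal R_2.\end{cases}$$
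These exponents satisfy the hypotheses of (22). Since $\delta_n\lesssim1$, Lemma 9 gives $|\Lambda_{\mathcal C_J}|\lesssim|J|\prod_n\langle h_n\rangle_J^{a_n}$. Hence
$$|\Lambda|\lesssim|H_1|^{x_1}|H_2|^{x_2}|H_3|^{1-x_1-x_2}.$$

The set $H$ does not depend on the model form, so the same bound holds for $\int B_R(f_1,f_2)f_3$. Take $H_3=\{|B_R(1_{H_1},1_{H_2})|>\lambda\}$, and let $f_3$ be $1_H$ times a suitable unimodular function. This gives
$$\|B_R(1_{H_1},1_{H_2})\|_{L^{1/(x_1+x_2),\infty}}\lesssim|H_1|^{x_1}|H_2|^{x_2}.\tag{23}$$

We use the bilinear Marcinkiewicz theorem [19] in the following form. If (23) holds at three noncollinear points of $(0,1)^2$, then $B_R$ maps $L^{1/x_1}\times L^{1/x_2}$ to $L^{1/(x_1+x_2)}$ at every interior point of their triangle. The norm depends only on the exponents and on the three constants.

The convex hull of $\mathcal R_1\cup\mathcal R_2$ is
$$\{(x_1,x_2)\in(0,1)^2:\ \tfrac12<x_1+x_2<\tfrac32\}.$$
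Each of its points is interior to a triangle with vertices in $\mathcal R_1\cup\mathcal R_2$. Choosing $\varepsilon$ suitable for these three vertices proves the theorem for $2/3<p<2$.

The hypotheses are symmetric in the indices $2$ and $3$. If $p\ge2$, then $p_2>2$. By the case just proved, the transpose of $B_R$ in the second variable maps $L^{p_1}\times L^{p'}$ to $L^{p_2'}$. Duality gives the bound for $B_R$.

Finally, the open convex region $\mathcal R_1$ corresponds to $p_2>2$ and $p<2$. There we used only the bound by $\Theta_k'$ in Lemma 8, whose proof works with $\beta=9d$. So $n_0=31d$ suffices in that region. ∎

## 6. Proof of Corollary 4

The symbol of the operator is $\widehat{\mathcal K}(\eta_1+X^{\mathsf T}\eta_2)$. Suppose first that $X$ is invertible, and take
$$L_1=\mathrm{Id},\qquad L_2=-(X^{\mathsf T})^{-1},\qquad L_3=(X^{\mathsf T})^{-1}-\mathrm{Id}.$$
Then $\|L_2^{-1}\|\le K$ and $\|L_3^{-1}\|\le K^2$.

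Put $\zeta_n=L_n^{-1}\eta_n$, where $\eta_1+\eta_2+\eta_3=0$. Then
$$\eta_1+X^{\mathsf T}\eta_2=\zeta_1-\zeta_2,\qquad\zeta_3-\zeta_2=-L_3^{-1}(\zeta_1-\zeta_2).$$
Choose $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,K^4]$. The operator is then the operator $B$ with
$$\mathfrak m(\zeta)=\widehat{\mathcal K}(\zeta_1-\zeta_2)\,\chi\Big(\frac{|\zeta_3-\zeta_2|^2}{|\zeta_1-\zeta_2|^2}\Big).$$
On the support of this symbol, $|\zeta_1-\zeta_2|$ is comparable to $\operatorname{dist}(\zeta,\Gamma)$. So $\mathfrak m$ satisfies the hypotheses of Theorem 3, up to a constant depending on $K$.

If $X$ is singular, approximate it by invertible matrices that satisfy the hypotheses with $2K$ in place of $K$. The symbols converge boundedly almost everywhere. The operators therefore converge pointwise on Schwartz functions, and Fatou's lemma completes the proof. ∎
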